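\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\BS}{{\mathbb S^2}}
\newcommand{\BR}{{\mathbb R^3}}
\newcommand{\dv}{\operatorname{div}_m}
\newcommand{\ini}{{\rm in}}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D_\ve}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
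\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CP}{\mathcal P}
\newcommand{\CR}{\mathcal R}
\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}
\newcommand{\FB}{\mathfrak B}
\newcommand{\Ee}{\mathfrak E_\ve}

\begin{document}

\title[The Doi-Onsager equation with general data]{The small Deborah number limit of the Doi-Onsager equation for weak solutions and general initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the Ericksen-Leslie equation from the Doi-Onsager equation with hydrodynamics in the framework of weak solutions, whose global existence we also prove. The initial distribution may be far from equilibrium, provided that at each point it lies in the basin of attraction of the nematic states. Every weak solution then converges at the optimal rate $O(\ve)$ for as long as the Ericksen-Leslie solution is smooth. This holds in the whole nematic range of the Maier-Saupe potential and without a non-degeneracy condition on the director. The initial layer changes the velocity by an explicit amount of order one. The proof uses a relative free energy, whose most singular term is removed by an exact identity on the sphere. For data of bounded energy we also pass to the limit for all time. The director equation and the Leslie stress are recovered exactly, and the Ericksen stress is recovered up to a defect measure.
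\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Doi-Onsager theory}
In Doi's kinetic theory \cite{Doi}, a solution of rigid rods is described by a velocity $v(x,t)$ and a probability density $f(x,m,t)$ for the direction $m\in\BS$ of the rods at $x\in\BR$. We study the inhomogeneous model of E and Zhang \cite{EZ} in the setting of Wang, Zhang and Zhang \cite{WZZ}. Thus the potential is of Maier-Saupe type, the Deborah number is $\ve$, the interaction length is $\sqrt\ve$, and there is no translational diffusion. In terms of the tangential gradient $\na_m$, the system is
\begin{align}
&\pa_tf+v\cdot\na f+\dv\big(f(b[v]+w)\big)=0,\label{DO1}\\
&\pa_tv+v\cdot\na v+\na p=\nu\Delta v+\beta\na\cdot\sigma[f,v]+\frac{\al\beta}\ve Q_f:\na(g_\ve*Q_f),\quad\na\cdot v=0.\label{DO2}
\end{align}
Here $\al,\beta,\nu>0$, $mm=m\otimes m$, $(\na\cdot\sigma)_j=\pa_i\sigma_{ij}$, and
\begin{align*}
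&Q_f=Q[f]=\int_\BS\big(mm-\tfrac13I\big)f\,dm,\qquad b[v]=(I-mm)\kappa m,\qquad\kappa_{ij}=\pa_jv_i,\\
&w=-\frac1\ve\na_m\big(\ln f-\al\,mm:g_\ve*Q_f\big),\qquad
\sigma[f,v]=\int_\BS\Big(\frac12(D:mm)mm-m\otimes w\Big)f\,dm,
\end{align*}
where $D=D_v=\frac12(\kappa+\kappa^T)$. In the notation of \cite{WZZ}, $\nu=\ga/Re$ and $\beta=(1-\ga)/Re$. As in that paper, $g_\ve(x)=\ve^{-3/2}g(x/\sqrt\ve)$ for a radial Schwartz function $g$ with
\[
\hat g(0)=1,\qquad0\le\hat g(\xi)<1\ \ (\xi\ne0),\qquad c_g=\frac16\int|y|^2g(y)\,dy>0 .
\]

Without flow and spatial dependence, the equation in the fast time $s=t/\ve$ is
\begin{equation}\label{hom}
\pa_sf=\CC(f):=\dv\CJ(f),\qquad\CJ(f)=\na_mf-\al f\na_m(mm:Q_f).
\end{equation}
It decreases the free energy $A[f]=\int_\BS f\ln f\,dm-\frac\al2|Q_f|^2$, whose critical points are classified in \cite{LZZ}. \emph{Throughout, $\al>\al^*\approx6.7314$.} This is the range in which there is a stable nematic family
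\[
\CM=\{h_n:n\in\BS\},\qquad h_n(m)=\frac{e^{\eta(m\cdot n)^2}}{\int_\BS e^{\eta(m'\cdot n)^2}dm'} .
\]
Here $S_l=\int P_l(m\cdot n)h_n\,dm$, with $P_l$ the Legendre polynomial, and $\eta>0$ is the largest root of $\eta=\al S_2$. One has $Q[h_n]=S_2(nn-\frac13I)$. Some of our statements use the condition
\begin{equation}\tag{M}\label{M}
\CM\text{ is the set of global minimizers of }A .
\end{equation}
It holds for $\al>7.5$, see \cite{LZZ,LW}. Near $\al^*$ the nematic states are only metastable.

\subsection{The Ericksen-Leslie theory}
The continuum theory describes the same material by a velocity $v$ and a unit director $n$. Put $\dot n=\pa_tn+v\cdot\na n$, $\Omega=\frac12(\kappa^T-\kappa)$ and $N=\dot n+\Omega n$. The equations are
\begin{align}
&n\times(k\Delta n-\ga_1N-\ga_2Dn)=0,\label{EL1}\\
&\pa_tv+v\cdot\na v+\na p=\nu\Delta v+\beta\na\cdot(\sigma^L+\sigma^E),\qquad\na\cdot v=0,\label{EL2}
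\end{align}
where $\sigma^E_{ij}=-k\,\pa_in\cdot\pa_jn$ and
\[
\sigma^L=\al_1(D:nn)nn+\al_2\,n\otimes N+\al_3\,N\otimes n+\al_4D+\al_5\,n\otimes Dn+\al_6\,Dn\otimes n .
\]
We use the coefficients of \cite{KD,EZ,WZZ}:
\begin{gather*}
k=2\al c_gS_2^2,\quad\ga_2=-S_2,\quad\al_1=-\tfrac12S_4,\quad\al_2=-\tfrac12(S_2+\ga_1),\quad\al_3=-\tfrac12(S_2-\ga_1),\\
\al_4=\tfrac4{15}-\tfrac5{21}S_2-\tfrac1{35}S_4,\quad\al_5=\tfrac17(S_4+6S_2),\quad\al_6=\tfrac17(S_4-S_2).
\end{gather*}
The constant $\ga_1>0$, written $S_2/\lambda$ in \cite{WZZ}, is defined in \eqref{gamma1}. Smooth solutions exist locally in time, and globally for small data \cite{WZZ2}. The existence of global weak solutions in three dimensions is open even for the simplified system, see \cite{WZZ2,DLS}.

\subsection{From the Doi-Onsager theory to the Ericksen-Leslie theory}
The limit $\ve\to0$ was computed formally by Kuzuu and Doi \cite{KD} and by E and Zhang \cite{EZ}; see also \cite{DFL}. Wang, Zhang and Zhang \cite{WZZ} gave the first proof. They treat strong solutions whose data agree with a Hilbert expansion through third order. In the arXiv version, which is the one we quote, they also require $|n\times c|\ge c_0>0$ for a fixed vector $c$. Liu and Wang \cite{LW} treated rough data of bounded energy for $\al>7.5$ with the fluid removed, and obtained the harmonic map heat flow. They pointed out the weak-solution limit with hydrodynamics as a challenging problem. We know of no earlier result on that problem, or on data far from local equilibrium.

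This paper treats both questions. We use the relative entropy method, in the spirit of \cite{SR,GLT}, together with the spectral information from \cite{WZZ}. There are three main points.
\begin{itemize}
\item[1.] The free energy is not convex. An exact decomposition of the relative free energy shows that it is coercive after a weighted $L^2$ term is added. This also covers the metastable range.
\item[2.] The relative energy inequality contains a quadratic term of size $1/\ve$, the nonlinear counterpart of the most singular term in \cite{WZZ}. We split the angular velocity of the approximate solution into a rigid rotation and a field that preserves the distribution. The first part is a commutator. The second is controlled by the dissipation through an identity on $\BS$, so no moving frame is needed.
\item[3.] In the initial layer the elastic stress has size $1/\ve$. The weight in the first point is chosen to be large there, with bounded integral in time.
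\end{itemize}

Our results stop short of a complete theory in two respects. After the first singular time of \eqref{EL1}--\eqref{EL2}, we do not show that the defect measure in the Ericksen stress vanishes; this would give global weak solutions of the Ericksen-Leslie equation. Also, like \cite{WZZ,LW}, we do not include translational diffusion.

\section{Presentation of main results}

We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the $L^2$ norm and inner product, $\iint$ for the integral over $\BR\times\BS$, and $\mathbb P$ for the Leray projection. We set
\[
\|\phi\|_{2,1}=\|\phi\|_{L^2(\BR;L^1(\BS))},\qquad\CD(q)=\int\min(|\xi|^2,\ve^{-1})\,|\hat q(\xi)|^2d\xi .
\]
The quantity $\CD(q)$ is comparable to the nonlocal elastic energy $\ve^{-1}\la q,q-g_\ve*q\ra$. Fix $n_\infty\in\BS$, and let $h_\infty=h_{n_\infty}$ and $Q_\infty=Q[h_\infty]$.

\subsection{Weak solutions}
For two fields of probability densities $f,F$, put $q=Q_f-Q_F$ and
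\[
H(f|F)=\int_\BS f\ln\frac fF\,dm,\qquad A_\ve[f|F]=\int H(f|F)\,dx-\frac\al2\la q,g_\ve*q\ra .
\]
The energy and the viscous form are
\[
\Ee=\frac{\|v\|^2}{2\beta}+\frac1\ve A_\ve[f|h_\infty],\qquad
a_f(v,Y)=\frac\nu\beta\la\na v,\na Y\ra+\frac12\iint f(D_v:mm)(D_Y:mm).
\]

\begin{Definition}
A weak solution on $[0,T]$ is a pair $(f,v)$ with the following properties.
\begin{itemize}
\item[(i)] $v\in C_w([0,T];L^2)\cap L^2(0,T;H^1)$. The function $f\ge0$ is weakly continuous from $[0,T]$ to $L^1_{loc}$, $\int_\BS f\,dm=1$, and $\int H(f|h_\infty)dx$ is bounded in time.
\item[(ii)] $\ve fw=-\na_mf+\al f\na_m(mm:g_\ve*Q_f)$ with $\sqrt f\,w\in L^2$, and \eqref{DO1}--\eqref{DO2} hold in the sense of distributions.
\item[(iii)] For every $t\in[0,T]$,
\begin{equation}\label{EI}
\Ee(t)+\int_0^t\Big(a_f(v,v)+\iint f|w|^2\Big)\le\Ee(0).
\end{equation}
\end{itemize}
\end{Definition}

\begin{Theorem}\label{thm:ex}
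Let $\ve>0$. For every divergence-free $v(0)\in L^2$ and every field of probability densities $f(0)$ with $\int H(f(0)|h_\infty)dx<\infty$, there is a weak solution defined for all $t\ge0$.
\end{Theorem}

We do not claim uniqueness. The theorems below apply to every weak solution.

\subsection{General initial data}
Let $\Phi_s$ be the flow of \eqref{hom}. Let $\FB$ be the set of positive probability densities $f\in H^4(\BS)$ for which $\Phi_sf$ converges to an element of $\CM$. We consider profiles with
\begin{equation}\label{data}
f_\ini-h_\infty\in H^7(\BR;H^5(\BS)),\quad f_\ini(x,\cdot)\in\FB\ \text{ for all }x,\quad v_\ini\in H^6,\quad\na\cdot v_\ini=0 .
\end{equation}
The limit $\lim_{s\to\infty}\Phi_sf_\ini(x)=h_{n_0(x)}$ defines a director $n_0$. The initial layer is
\[
f^I(s,x)=\Phi_sf_\ini(x)-h_{n_0(x)},\qquad v^I=-\frac\beta2\,\mathbb P\,\na\cdot Q[f^I].
\]
By Proposition \ref{prop:flow}, we may take $n_0-n_\infty\in H^7$, and the layer decays exponentially in $s$. The actual data may be rough perturbations of the profile. We measure them by
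\[
\delta_\ve=\|v^\ve(0)-v_\ini\|^2+\frac1\ve\int H\big(f^\ve(0)\,|\,f_\ini+\ve f'\big)dx .
\]
Here $f'$ is any function with $\int_\BS f'dm=0$ that is bounded in $H^5(\BR;H^4(\BS))$ uniformly in $\ve$, for instance $f'=0$.

\begin{Theorem}\label{thm:main}
Let $\al>\al^*$ and assume \eqref{data}. Let $(n,v_0)$ solve \eqref{EL1}--\eqref{EL2} with
\begin{equation}\label{reg}
n-n_\infty\in C([0,T];H^7),\qquad v_0\in C([0,T];H^6),
\end{equation}
and with initial values
\begin{equation}\label{jump}
n(0)=n_0,\qquad v_0(0)=v_\ini+\frac\beta2\,\mathbb P\,\na\cdot\big(Q[f_\ini]-Q[h_{n_0}]\big).
\end{equation}
There are $\ve_0,\delta_0,C>0$ with the following property. Let $\ve<\ve_0$, and let $(f^\ve,v^\ve)$ be a weak solution on $[0,T]$. Suppose that \eqref{M} holds or that $\delta_\ve\le\delta_0\sqrt\ve$. Then the errors
\[
f_R=f^\ve-h_n-f^I(t/\ve),\qquad v_R=v^\ve-v_0-v^I(t/\ve)
\]
satisfy
\begin{equation}\label{mainest}
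\sup_{[0,T]}\Big(\|f_R\|_{2,1}^2+\CD(Q[f_R])+\|v_R\|^2\Big)+\int_0^T\|\na v_R\|^2\le C(\ve^2+\delta_\ve).
\end{equation}
Moreover, there is a scalar $p_0$ such that for every $t_0\in(0,T)$,
\begin{equation}\label{stressest}
\int_{t_0}^T\big\|\sigma[f^\ve,v^\ve]-\sigma^L-p_0I\big\|^2\le C(t_0)(\ve^2+\delta_\ve).
\end{equation}
The rate is optimal. If $\delta_\ve\to0$ and $S_2\,n\cdot Dn\not\equiv2k|\na n|^2$ on $\BR\times(t_0,T)$, then
\begin{equation}\label{sharp}
\liminf_{\ve\to0}\ \ve^{-2}\int_{t_0}^T\|f^\ve-h_n\|_{2,1}^2>0 .
\end{equation}
\end{Theorem}

\begin{Remark}
Data independent of $\ve$ have $\delta_\ve=0$. The data of \cite{WZZ} correspond to $f_\ini=h_{n_0}$ and $\delta_\ve=O(\ve^2)$. The condition for \eqref{sharp} holds for small $t_0$ if, for example, $v_0(0)=0$ and $n_0$ is not constant.
\end{Remark}

\begin{Remark}
The set $\FB$ is an open neighborhood of $\CM$. Since $A$ is a strict Lyapunov functional, $\FB$ also contains every positive density in $H^4$ whose free energy is below that of all critical points outside $\CM$.
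\end{Remark}

\begin{Remark}
The correction in \eqref{jump} is not zero in general. Take $v_\ini=0$, and let $f_\ini(x,\cdot)\in\FB$ be axially symmetric about $n_\infty$. Then $n_0=n_\infty$ and $Q[f_\ini]-Q_\infty=a(x)(n_\infty n_\infty-\frac13I)$ for a scalar $a$. Hence $v_0(0)=\frac\beta2\mathbb P\big((n_\infty\cdot\na a)n_\infty\big)$, and the relaxation sets a fluid at rest in motion.
\end{Remark}

\subsection{Data of bounded energy}
The next result allows defects and is global in time. If $Q_0=Q[h_n]$ is a Sobolev map, we put $\pa_in=S_2^{-1}(\pa_iQ_0)n$ and $\dot n=S_2^{-1}\dot Q_0n$, where $\dot Q_0=\pa_tQ_0+v\cdot\na Q_0$. The equations below do not depend on the sign chosen for $n$.

\begin{Theorem}\label{thm:global}
Assume \eqref{M}. Let $(f^\ve,v^\ve)$ be global weak solutions.

{\rm(a)} Suppose that $\Ee(0)+\|Q[f^\ve(0)]-Q_\infty\|^2$ is bounded. Along a subsequence, for every $T$,
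\[
f^\ve\to h_n\ \text{ in }C\big([0,T];L^2_{loc}(\BR;L^1(\BS))\big),\qquad v^\ve\to v\ \text{ in }C_w([0,T];L^2)\cap L^2_{loc},
\]
with $\na n\in L^\infty_tL^2_x$ and $\dot n,\na v\in L^2_{t,x}$. Equation \eqref{EL1} holds in the weak form
\begin{equation}\label{weakEL}
\int_0^\infty\!\!\int(\ga_1N+\ga_2Dn)\cdot Bn+k\,(\pa_iB)n\cdot\pa_in\,dxdt=0
\end{equation}
for all antisymmetric $B\in C_c^\infty$. Equation \eqref{EL2} holds with $\sigma^E$ replaced by $\sigma^E-\mathfrak d$, where $\mathfrak d(t)$ is a symmetric matrix-valued measure. For some $c>0$ and almost every $t$,
\begin{multline}\label{limEI}
\frac{\|v(t)\|^2}{2\beta}+\frac k2\|\na n(t)\|^2+c\,|\mathfrak d(t)|(\BR)\\
+\int_0^t\!\!\int\Big(\frac\nu\beta|\na v|^2+\sigma^L_{ij}\pa_iv_j+\dot n\cdot(\ga_1N+\ga_2Dn)\Big)\le\limsup_{\ve\to0}\Ee(0).
\end{multline}

{\rm(b)} Let $(n,v_0)$ solve \eqref{EL1}--\eqref{EL2} with the regularity \eqref{reg}, and let $f^\ve(0)=h_{n^\ve}$ for a unit field $n^\ve$ with $n^\ve-n_\infty\in H^1$. For small $\ve$, the left side of \eqref{mainest}, with $f^I=0$ and $v^I=0$, is at most
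\[
C\big(\ve+\|n^\ve-n(0)\|_{H^1}^2+\|v^\ve(0)-v_0(0)\|^2\big).
\]
If this bound tends to zero, then $\mathfrak d=0$ on $[0,T]$.
\end{Theorem}

Solutions of the Ericksen-Leslie equation with a defect measure in the stress were studied in a different setting by Lasarzik \cite{Las}.

\section{Stability of the nematic equilibria and the Leslie stress}

For $h=h_n$ and $e\perp n$, put $\pa_eh=2\eta(m\cdot n)(m\cdot e)h$. These functions form the tangent space $T_h\CM$. For an antisymmetric matrix $B$ we have
\begin{equation}\label{rot}
\dv(hBm)=-\pa_{Bn}h .
\end{equation}
Write $\CC(f)=\Delta_mf+\CB(f,f)$ with $\CB$ symmetric and bilinear, and let $\CG_f=\Delta_m+2\CB(f,\cdot)$ be the linearization at $f$. Following \cite{WZZ}, set
\[
\CA\phi=-\dv(h\na_m\phi),\qquad\CH\phi=\frac\phi h-\al\,mm:Q[\phi].
\]
On functions of mean zero, $\CG_h=-\CA\CH$. By rotational symmetry there is $\ga_1>0$ with
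\begin{equation}\label{gamma1}
\int_\BS\pa_eh\,\CA^{-1}\pa_{e'}h\,dm=\ga_1\,e\cdot e'\qquad(e,e'\perp n).
\end{equation}
We use the following result of Wang, Zhang and Zhang \cite[Section 4]{WZZ}.

\begin{Proposition}\label{prop:H}
Let $\phi\in L^2(\BS)$ have mean zero. Then $\int_\BS\phi\,\CH\phi\,dm\ge0$, with equality if and only if $\phi\in T_h\CM$. In that case $\CH\phi=0$.
\end{Proposition}

\subsection{A finite dimensional potential}
For symmetric traceless $P$, let
\[
\Gamma(P)=\frac\al2|P|^2-\ln\int_\BS e^{\al\,mm:P}dm,\qquad\CN=\{Q[h]:h\in\CM\}.
\]

\begin{Lemma}\label{lem:Gamma}
There is $r_0>0$ such that $\Gamma(P)\ge\Gamma(Q_\infty)$ whenever $\operatorname{dist}(P,\CN)\le r_0$. Under \eqref{M} the inequality holds for all $P$, with equality only on $\CN$.
\end{Lemma}

\begin{proof}
On $\CN$ the function $\Gamma$ is constant and $\na\Gamma=0$. Its Hessian at $Q_h$ is $\al(1-\al\Sigma)$, where $\Sigma>0$ is the covariance of $mm$ under $h$. If $\Sigma G=cG$, then $\phi=h(mm-Q_h):G$ satisfies $Q[\phi]=cG$ and $\int\phi\CH\phi=c(1-\al c)|G|^2$. By Proposition \ref{prop:H}, $\al c\le1$, and equality forces $G$ to be tangent to $\CN$. So the Hessian is positive definite in the normal directions. Taylor's formula at the nearest point of $\CN$ gives the first claim. The second follows from the Gibbs variational principle $\Gamma(P)=\min_f\big(A[f]+\frac\al2|P-Q_f|^2\big)$.
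\end{proof}

\subsection{The homogeneous flow}
The drift in \eqref{hom} is bounded with all its derivatives. Hence $\Phi_s$ is global, preserves positivity, is smoothing, and depends smoothly on the datum in $H^j(\BS)$. The next statement is a smooth version of the principle of linearized stability for a manifold of equilibria; compare \cite{PSZ}.

\begin{Proposition}\label{prop:flow}
Let $j\in\{4,5\}$. The set $\FB\cap H^j$ is open among the probability densities in $H^j$. On this set $\Phi_sf=\Pi(f)+\ell(s,f)$, where $\Pi$ is a smooth map into $\CM$. There is $c_0>0$ such that, for each $i\ge0$, $\|D_f^i\ell(s,f)\|\le C_ie^{-c_0s}$ in $H^j$, uniformly on compact subsets.
\end{Proposition}

\begin{proof}
Fix $h=h_{\bar n}$. On functions of mean zero, $\CG_h$ is a first order perturbation of $\Delta_m$. It therefore generates an analytic semigroup and has compact resolvent. By Proposition \ref{prop:H} it is symmetric and nonpositive for the inner product $\int\phi\,\CA^{-1}\phi'$, with kernel $T_h\CM$. Let $P_0$ be the spectral projection onto the kernel, and $P_-=1-P_0$. For some $c_0>0$,
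\[
\|e^{s\CG_h}P_-\|_{H^{j-1}\to H^j}\le C(1+s^{-1/2})e^{-2c_0s}.
\]
For $n$ near $\bar n$ and small $a\in P_-H^j$, consider
\[
\ell(s)=e^{s\CG_h}a+\int_0^se^{(s-s')\CG_h}P_-\mathfrak n\,ds'-\int_s^\infty P_0\mathfrak n\,ds',\qquad\mathfrak n=\CB\big(2(h_n-h)+\ell,\ell\big).
\]
The map $\CB:H^j\times H^j\to H^{j-1}$ is bounded. So the implicit function theorem gives a solution $\ell[n,a]$, smooth in $(n,a)$ for the norm $\sup_se^{c_0s}\|\ell(s)\|_{H^j}$, with $\ell[n,0]=0$. The function $h_n+\ell[n,a]$ solves \eqref{hom}.

At $(\bar n,0)$ the map $(n,a)\mapsto h_n+\ell[n,a](0)$ has the invertible derivative $(e,a)\mapsto\pa_eh+a$. It is a local diffeomorphism, which proves the proposition near $\CM$. For general $f\in\FB$, compose with $\Phi_{s_0}$ for a large $s_0$.
\end{proof}

\subsection{The Leslie stress}
We record the computation of \cite{KD,EZ} in the form needed below.

\begin{Lemma}\label{lem:Leslie}
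Let $h=h_n$, $\dot n\perp n$, $\operatorname{tr}\kappa=0$ and $b=(I-mm)\kappa m$. The equation
\begin{equation}\label{W0}
\pa_{\dot n}h+\dv\big(h(b+W_0)\big)=0
\end{equation}
has exactly one solution of the form $W_0=-\na_m\psi_0$, and we may take $\psi_0=\frac12D:mm-\CA^{-1}\pa_Nh$. For $e\perp n$, for antisymmetric $B$, and for some scalar $p_0$,
\begin{gather}
\int\psi_0\,\pa_eh\,dm=-(\ga_1N+\ga_2Dn)\cdot e,\qquad\int hW_0\cdot Bm\,dm=(\ga_1N+\ga_2Dn)\cdot Bn,\label{torque}\\
\int\Big(\frac12(D:mm)mm-m\otimes W_0\Big)h\,dm=\sigma^L+p_0I,\label{sigma0}\\
\int\Big(\frac12(D:mm)^2+|W_0|^2\Big)h\,dm=\sigma^L_{ij}\kappa_{ji}+\dot n\cdot(\ga_1N+\ga_2Dn).\label{diss0}
\end{gather}
\end{Lemma}

\begin{proof}
Since $b=-\Omega m+\frac12\na_m(D:mm)$, \eqref{rot} turns \eqref{W0} into $\pa_Nh=\CA(\frac12D:mm-\psi_0)$. The first formula in \eqref{torque} follows from \eqref{gamma1} and $Q[\pa_eh]=S_2(e\otimes n+n\otimes e)$. The second follows from the first and \eqref{rot}. It shows that the two sides of \eqref{sigma0} have the same antisymmetric part, because $\al_3-\al_2=\ga_1$ and $\al_6-\al_5=\ga_2$.

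Testing \eqref{W0} with $mm$ shows that the symmetric part of the left side of \eqref{sigma0} is
\[
-\frac12\int(D:mm)mm\,h\,dm-\frac{S_2}2(n\otimes N+N\otimes n)+\frac{S_2}2(n\otimes Dn+Dn\otimes n)+\frac{1-S_2}3D .
\]
Modulo multiples of $I$, the integral equals (see \cite[Section 8]{WZZ})
\[
S_4(D:nn)nn+\frac27(S_2-S_4)(n\otimes Dn+Dn\otimes n)+2\Big(\frac{S_4}{35}-\frac{2S_2}{21}+\frac1{15}\Big)D .
\]
This gives \eqref{sigma0}. Finally, testing \eqref{W0} with $\psi_0$ gives $\int hW_0\cdot(b+W_0)\,dm=\dot n\cdot(\ga_1N+\ga_2Dn)$. Adding the contraction of \eqref{sigma0} with $\kappa$ gives \eqref{diss0}.
\end{proof}

\section{The relative free energy}

\subsection{Approximate solutions and the stability estimate}
Let $\CR=m\times\na_m$. Let $\theta=e^{-ct/\ve}$ for a fixed $c>0$, or let $\theta=0$, and put
\[
\Lambda=1+\frac\theta\ve,\qquad\text{so that}\quad\Lambda'\le0,\quad\Lambda\le\frac2\ve,\quad\int_0^T\Lambda\,dt\le C .
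\]
Consider a field of probability densities $F$ and a divergence-free field $V$, both depending on $\ve$, with
\[
F-h_\infty\in C_t(H^3_xH^3_m)\cap C^1_t(H^2_xH^2_m),\qquad V\in C_tH^3\cap C^1_tH^1 .
\]
Let $W$ be the field $w$ associated with $F$. Let $r$ and $R$ be residuals such that
\begin{align}
&\pa_tF+V\cdot\na F+\dv(FZ)=0,\qquad Z=b[V]+W+r,\label{app1}\\
&\pa_tV+V\cdot\na V+\na P=\nu\Delta V+\beta\na\cdot\sigma[F,V]+\frac{\al\beta}\ve Q_F:\na(g_\ve*Q_F)+\beta R.\label{app2}
\end{align}
We call $(F,V)$ \emph{admissible} if the following bounds hold on $[0,T]$, with $C$ independent of $\ve$.
\begin{itemize}
\item[(A1)] $C^{-1}\le F\le C$, $|\na F|+|\na V|\le C$, and $|F-h_n|\le C(\ve+\theta)$ for a unit field $n(x,t)$.
\item[(A2)] $|W|+|\na W|\le C\Lambda$.
\item[(A3)] $|r|+\|r\|_{L^2_xL^\infty_m}\le C\ve$ and $\|R\|\le C(\ve+\theta)$.
\item[(A4)] There are an antisymmetric matrix $B(x,t)$ and a scalar $\zeta(x,m,t)$, of class $C^1$ in $m$, with $|B|+|\na B|+|\zeta|\le C$ and $|F(Z-Bm)-\CR\zeta|\le C\ve\Lambda^2$.
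\end{itemize}
For a weak solution $(f,v)$ we use throughout this section the notation
\[
u=v-V,\quad\phi=f-F,\quad z=w-W,\quad q=Q[\phi],\quad G=g_\ve*q,\quad a=mm:G .
\]
The field $G$ is bounded, $\|G\|\le\|q\|\le\|\phi\|_{2,1}$, and
\begin{equation}\label{fz}
\ve fz=-F\na_m(f/F)+\al f\na_ma .
\end{equation}
With a constant $C_1$ to be fixed in Lemma \ref{lem:coer}, define
\[
E_0=\frac{\|u\|^2}{2\beta}+\frac1\ve A_\ve[f|F],\qquad E=E_0+C_1\Lambda\|q\|^2,\qquad\mathfrak F=\frac\nu\beta\|\na u\|^2+\iint f|z|^2 .
\]

\begin{Proposition}\label{prop:stab}
Let $(F,V)$ be admissible and let $\ve$ be small. Assume \eqref{M}, or assume that $\|G(0)\|_{L^\infty}<r_0$ and $E(0)\le\delta_1\sqrt\ve$ with $\delta_1$ small. Then
\[
\sup_{[0,T]}\Big(\|u\|^2+\Lambda\int H(f|F)\,dx+\CD(q)\Big)+\int_0^T\mathfrak F\le C\big(E(0)+\ve^2\big).
\]
\end{Proposition}

The proof rests on the four lemmas below. Differential inequalities are understood after integration from $0$ to $t$.

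\subsection{The relative energy inequality}
Let
\[
\psi=\frac1\ve\Big(\ln\frac F{h_\infty}-\al\,mm:g_\ve*(Q_F-Q_\infty)\Big),\qquad\text{so that}\quad W=-\na_m\psi .
\]

\begin{Lemma}\label{lem:rel}
With $\CS=\frac\al\ve\iint\phi\,(V\cdot\na a+Z\cdot\na_ma)$, we have
\begin{align*}
\frac{dE_0}{dt}+\mathfrak F\le{}&-\frac1\beta\la u,u\cdot\na V\ra-\frac12\iint\phi(D_V:mm)(D_u:mm)\\
&+\iint\phi\,\big(b[u]\cdot W-u\cdot\na\psi\big)+\iint fr\cdot z-\la R,u\ra-\CS .
\end{align*}
\end{Lemma}

\begin{proof}
For divergence-free $Y$, put
\[
\CK_f(Y)=\frac\al\ve\int Q_f:(Y\cdot\na)g_\ve*Q_f\,dx,\qquad\CP_f(Y)=\CK_f(Y)+\iint fb[Y]\cdot w .
\]
The weak form of \eqref{DO2} is $\frac d{dt}\la v,Y\ra=\la v,\pa_tY+v\cdot\na Y\ra-\beta a_f(v,Y)+\beta\CP_f(Y)$. By density, $V$ and $\psi$ may be used as test functions. We have $E_0=\Ee+I_1+I_2$, where
\[
I_1=\frac1{2\beta}\big(\|V\|^2-2\la v,V\ra\big),\qquad I_2=-\frac1\ve A_\ve[F|h_\infty]-\iint\psi\phi .
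\]
Testing \eqref{DO2} with $V$ and \eqref{app2} with $u$ gives
\begin{equation}\label{I1}
I_1'=a_f(v,V)+a_F(V,u)-\CP_f(V)-\CP_F(u)-\la R,u\ra-\frac1\beta\la u,u\cdot\na V\ra .
\end{equation}
Testing \eqref{DO1} with $\psi$, and using $\iint FY\cdot\na\psi=-\CK_F(Y)$, gives
\[
I_2'=-\iint\phi\,\pa_t\psi-\iint\phi\,v\cdot\na\psi+\CK_F(v)+\iint f(b[v]+w)\cdot W .
\]
Now $\iint\phi\,\pa_t\psi=\ve^{-1}\iint\pa_tF\,(\phi/F-\al a)$, and we insert \eqref{app1}. The term $-V\cdot\na F$ contributes
\[
-\iint\phi\,V\cdot\na\psi-\CK_f(V)+\CK_F(V)+\frac\al\ve\iint\phi\,V\cdot\na a .
\]
By \eqref{fz}, the term $-\dv(FZ)$ contributes $-\iint fZ\cdot z+\frac\al\ve\iint\phi\,Z\cdot\na_ma$. Therefore
\begin{equation}\label{I2}
I_2'=-\iint\phi\,u\cdot\na\psi+\CK_f(V)+\CK_F(u)+\iint f\big(Z\cdot z+(b[v]+w)\cdot W\big)-\CS .
\end{equation}
Add \eqref{EI}, \eqref{I1} and \eqref{I2}. The terms $\CK$ cancel. The viscous terms give $-a_f(u,u)-\frac12\iint\phi(D_V:mm)(D_u:mm)$. The remaining terms are the integral of
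\[
f\big(-|w|^2+Z\cdot z+(b[v]+w)\cdot W-b[V]\cdot w\big)-Fb[u]\cdot W=-f|z|^2+fr\cdot z+\phi\,b[u]\cdot W .\qedhere
\]
\end{proof}

\subsection{The lower bound}

\begin{Lemma}\label{lem:coer}
There is $C_1$ with the following property. If \eqref{M} holds, or if $\|G(t)\|_{L^\infty}\le r_0$, then at time $t$
\[
\|u\|^2+\Lambda\int H(f|F)\,dx+\Lambda\|\phi\|_{2,1}^2+\CD(q)\le CE .
\]
\end{Lemma}

\begin{proof}
Put $\tilde f=Fe^{\al a}/\int_\BS Fe^{\al a}dm$. Then
\begin{equation}\label{HH}
H(f|F)=H(f|\tilde f)+\al Q_f:G-\ln\int Fe^{\al a}dm\le H(f|\tilde f)+\al\,q:G,
\end{equation}
by Jensen's inequality. The equality in \eqref{HH} gives the decomposition
\begin{equation}\label{dec}
A_\ve[f|F]=\int H(f|\tilde f)\,dx+\frac\al2\la q-G,G\ra+\int j_F(G)\,dx,
\end{equation}
where $j_F(G)=\frac\al2|G|^2+\al Q_F:G-\ln\int Fe^{\al a}dm$.

For $h=h_n$ we have $j_h(G)=\Gamma(Q_h+G)-\Gamma(Q_h)\ge0$ by Lemma \ref{lem:Gamma}. The function $j_F$ and its gradient vanish at $G=0$, and its Hessian is Lipschitz in $F$. So (A1) gives $j_F(G)\ge-C_0\ve\Lambda|G|^2$. Take $C_1=C_0+1$. Then
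\[
E\ge\frac{\|u\|^2}{2\beta}+\frac1\ve\int H(f|\tilde f)\,dx+\frac\al{2\ve}\la q-G,G\ra+\Lambda\|q\|^2 .
\]
Since $|\xi|^2\hat g^2\le C\hat g(1-\hat g)$, the third term is at least $c\|\na G\|^2$. Now \eqref{HH} and Pinsker's inequality $\|\phi\|_{L^1_m}^2\le2H(f|F)$ give all the bounds except the last.

For the last, write $q=Q[f-\tilde f]+Q[\tilde f-F]$. By (A1), $|\na Q[\tilde f-F]|\le C(|G|+|\na G|)$. Hence
\[
\CD(q)\le\frac C\ve\|f-\tilde f\|_{2,1}^2+C\|G\|_{H^1}^2\le CE .\qedhere
\]
\end{proof}

\subsection{The singular term}
Write $d_\ve q(x,y)=\big(q(x+\sqrt\ve y)-q(x)\big)/\sqrt\ve$. By Plancherel's theorem, for every rapidly decreasing weight $\rho\ge0$,
\begin{equation}\label{dq}
\int\!\!\int\rho(y)|d_\ve q|^2dxdy\le C\CD(q).
\end{equation}
Commutator formulas of the following kind also play a central role in \cite{LW}.

\begin{Lemma}\label{lem:comm}
Let $q\in L^2$ be a symmetric matrix field. Let $Y$ be divergence-free and $B$ antisymmetric, both bounded and Lipschitz. Then
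\begin{align}
\frac1\ve\int q:(Y\cdot\na)g_\ve*q\,dx&=-\frac14\int\!\!\int|d_\ve q|^2\,d_\ve Y\cdot\na g(y)\,dxdy,\label{c1}\\
\frac1\ve\int[B,q]:g_\ve*q\,dx&=-\frac12\int\!\!\int g(y)\,[d_\ve B,q(x)]:d_\ve q\,dxdy.\label{c2}
\end{align}
Formula \eqref{c2} also holds for bounded $q$ if $B$ has compact support.
\end{Lemma}

\begin{proof}
By symmetrization, the integral on the left of \eqref{c1} is
\[
\frac12\int\!\!\int q(x):q(x')\,(Y(x)-Y(x'))\cdot\na g_\ve(x-x')\,dxdx'.
\]
Since $\na\cdot Y=0$, the kernel has integral zero in each variable. So $q(x):q(x')$ may be replaced by $-\frac12|q(x)-q(x')|^2$. For \eqref{c2}, symmetrize in the same way and use that $q\mapsto[B,q]$ is skew-adjoint. Then put $x'=x+\sqrt\ve y$.
\end{proof}

The next identity is the key to the estimate of $\CS$.

\begin{Lemma}\label{lem:key}
Let $0\le f\in W^{1,1}(\BS)$, and let $F>0$, $a$ and $\zeta$ be $C^1$ functions on $\BS$. If $fz$ is given by \eqref{fz}, then
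\[
\int_\BS\frac fF\,\CR\zeta\cdot z\,dm=\frac\al\ve\int_\BS\frac fF\,\CR\zeta\cdot\na_ma\,dm=\al\int_\BS\frac\zeta F\,f\,(m\times z)\cdot\na_ma\,dm .
\]
\end{Lemma}

\begin{proof}
Rotated gradients are orthogonal to gradients in $L^2(\BS)$. Hence $\int\CR\zeta\cdot\na_m(f/F)=0$, which gives the first equality. Likewise $\int\CR(\zeta f/F)\cdot\na_ma=0$, so
\[
\int\frac fF\,\CR\zeta\cdot\na_ma=-\int\zeta\,\CR(f/F)\cdot\na_ma .
\]
By \eqref{fz}, $F\CR(f/F)=-\ve f\,m\times z+\al f\,\CR a$. Since $\CR a\cdot\na_ma=0$ pointwise, the second equality follows.
\end{proof}

By (A4), $Z=Bm+F^{-1}\CR\zeta+O(\ve\Lambda^2)$. We estimate the four resulting parts of $\CS$.
\begin{itemize}
\item The part with $V\cdot\na a$ is at most $C\CD(q)$, by \eqref{c1} and \eqref{dq}.
\item Since $\int\phi\,Bm\cdot\na_ma\,dm=[B,q]:G$, the part with $Bm$ is at most $C\|q\|\CD(q)^{1/2}$, by \eqref{c2} and \eqref{dq}.
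\item In the part with $\CR\zeta$, we may replace $\phi/F$ by $f/F$, because $\int\CR\zeta\cdot\na_ma=0$. By Lemma \ref{lem:key} this part is at most $C\|G\|\,\|\sqrt f\,z\|$.
\item The remainder is at most $C\Lambda^2\|\phi\|_{2,1}\|G\|$.
\end{itemize}
Altogether,
\begin{equation}\label{S}
|\CS|\le C\big(\CD(q)+\Lambda^2\|\phi\|_{2,1}^2\big)+\frac18\mathfrak F .
\end{equation}

\subsection{Error estimates}
\begin{proof}[Proof of Proposition \ref{prop:stab}]
The second moments of \eqref{DO1} and \eqref{app1} give
\begin{equation}\label{qeq}
\pa_tq+v\cdot\na q=-u\cdot\na Q_F+\int_\BS\big(f(b[u]+z-r)+\phi Z\big)\cdot\na_m(mm)\,dm .
\end{equation}
The right side is in $L^2_{t,x}$, $v\in L^2_tH^1$, and $q$ is bounded. By the DiPerna-Lions theory \cite{DL}, $q\in C([0,T];L^2)$ and we may test \eqref{qeq} with $q$. Since $|Z|\le C\Lambda$ and $\Lambda'\le0$,
\begin{align*}
\frac d{dt}\big(C_1\Lambda\|q\|^2\big)&\le C\Lambda\|q\|\big(\|u\|+\mathfrak F^{1/2}+\ve+\Lambda\|\phi\|_{2,1}\big)\\
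&\le\frac18\mathfrak F+C\big(\|u\|^2+\Lambda^2\|\phi\|_{2,1}^2+\ve^2\big).
\end{align*}

We turn to the right side of Lemma \ref{lem:rel}. By (A2), the oscillation of $\na\psi$ over $\BS$ is at most $C\Lambda$, and $\phi$ has mean zero. So the first three terms are at most
\[
C\|u\|^2+C\Lambda\|\phi\|_{2,1}\|u\|_{H^1}\le\frac18\mathfrak F+C\big(\|u\|^2+\Lambda^2\|\phi\|_{2,1}^2\big).
\]
By (A3), the next two are at most $\frac18\mathfrak F+\Lambda\|u\|^2+C(\ve^2+\ve\theta)$, where we used $\theta^2/\Lambda\le\ve\theta$. Combining this with \eqref{S}, we obtain
\[
\frac{dE}{dt}+\frac12\mathfrak F\le C\Lambda E+C(\ve^2+\ve\theta)
\]
on any interval $[0,t]$ on which Lemma \ref{lem:coer} applies. Since $\int\Lambda\le C$ and $\int\theta\le C\ve$, Gronwall's inequality gives the asserted bound on that interval.

This finishes the proof under \eqref{M}. In the other case, the Cauchy-Schwarz inequality gives
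\[
\|G\|_{L^\infty}^2\le C\CD(q)\int_\BR\frac{\hat g(\sqrt\ve\xi)^2}{\min(|\xi|^2,\ve^{-1})}\,d\xi\le C\ve^{-1/2}\CD(q).
\]
Hence $\|G\|_{L^\infty}^2\le C(\delta_1+\ve^{3/2})\le r_0^2/4$ for as long as $\|G\|_{L^\infty}\le r_0$. Since $\|G(t)\|_{L^\infty}$ is continuous in $t$, the bound persists up to time $T$.
\end{proof}

\section{Small Deborah number limit for general data}

\subsection{Hilbert expansion with an initial layer}
We work under the assumptions of Theorem \ref{thm:main} and write $h=h_{n(x,t)}$, $h^0=h_{n_0}$ and $\CF=h^0+f^I=\Phi_sf_\ini$.

\begin{Proposition}\label{prop:app}
For small $\ve$ there is an admissible pair
\begin{equation}\label{ansatz}
F=h+f^I(t/\ve)+\ve\big(f_1(t)+f_1^I(t/\ve)\big),\qquad V=v_0+v^I(t/\ve),
\end{equation}
with $F(0)=f_\ini+\ve f'$ and $V(0)=v_\ini$. The functions $f_1$ and $f_1^I$ are bounded in $H^5(\BR;H^4(\BS))$.
\end{Proposition}

\begin{proof}
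Let $X^j=H^j(\BR;H^4(\BS))$. In this proof $O(\delta)$ denotes a term bounded by $C\delta$ in $H^3(\BR;H^3(\BS))$, a space which embeds in $W^{1,\infty}$. The operator $L_\ve=\ve^{-1}(g_\ve*\cdot-1)$ satisfies
\[
\|L_\ve\varphi\|_{H^j}\le C\|\varphi\|_{H^{j+2}},\qquad\|(L_\ve-c_g\Delta)\varphi\|_{H^j}\le C\ve\|\varphi\|_{H^{j+4}} .
\]
Put
\[
\CT(F,V)=V\cdot\na F+\dv\big(Fb[V]+\al c_gF\na_m(mm:\Delta Q_F)\big).
\]

\textbf{Step 1. The outer expansion.}
By \eqref{reg} and the equations, $h-h_\infty\in C_tX^7\cap C^1_tX^5\cap C^2_tX^3$ and $v_0\in C^1_tH^4$. Let $\psi_0,W_0$ be given by Lemma \ref{lem:Leslie} for $(n,v_0)$. By \eqref{torque} and \eqref{EL1}, for $e\perp n$,
\[
\int(\psi_0+\al c_g\,mm:\Delta Q_h)\,\pa_eh\,dm=e\cdot(k\Delta n-\ga_1N-\ga_2Dn)=0 .
\]
By Proposition \ref{prop:H} and the Fredholm alternative, there is a unique $f_1^\perp$ of mean zero, orthogonal to $T_h\CM$, with
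\begin{equation}\label{f1}
\CH f_1^\perp=\psi_0+\al c_g\,mm:\Delta Q_h+\text{(a function of $x,t$)}.
\end{equation}
It depends smoothly on $n$ and linearly on $(D,N,\Delta Q_h)$. So $f_1^\perp\in C_tX^5\cap C^1_tX^3$. For $f_1=f_1^\perp+f_1^\top$ with any $f_1^\top\in T_h\CM$, equation \eqref{W0} becomes
\begin{equation}\label{outer}
\pa_th+\CT(h,v_0)=\CG_hf_1 .
\end{equation}

\textbf{Step 2. The layer.}
The closure of the range of $f_\ini$ is a compact subset of $\FB$. By Proposition \ref{prop:flow}, so is the closure of the range of $\CF$. In particular $\inf\CF>0$. The chain rule gives
\[
\|f^I(s)\|_{H^7_xH^5_m}+\|v^I(s)\|_{H^6}\le Ce^{-c_0s}.
\]
Let $y(s)$ solve $\pa_sy=\CG_\CF y+\mathfrak s$ with $y(0)=f'-f_1^\perp(0)$, where
\[
\mathfrak s=2\CB\big(f^I,f_1^\perp(0)+s\,\pa_th(0)\big)-\CT\big(\CF,v_0(0)+v^I\big)+\CT\big(h^0,v_0(0)\big).
\]
The source has mean zero, and $\|\mathfrak s(s)\|_{X^5}\le C(1+s)e^{-c_0s}$. By Duhamel's formula,
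\[
y(s)=D\Phi_s(f_\ini)\,y(0)+\int_0^sD\Phi_{s-s'}(\CF(s'))\,\mathfrak s(s')\,ds'.
\]
Insert $\Phi=\Pi+\ell$ and use $\Pi(\CF)=h^0$. We find that $y$ converges to
\[
y_\infty=D\Pi(f_\ini)\,y(0)+\int_0^\infty D\Pi(\CF)\,\mathfrak s\,ds'\in T_{h^0}\CM,
\]
and that $f_1^I:=y-y_\infty$ satisfies $\|f_1^I(s)\|_{X^5}\le C(1+s)^2e^{-c_0s}$.

Let $f_1^\top(x,t)$ be the orthogonal projection of $y_\infty(x)$ onto $T_{h(x,t)}\CM$. Then $f_1\in C_tX^5\cap C_t^1X^3$, and \eqref{ansatz} has the required initial values. Since $\CG_\CF y_\infty=2\CB(f^I,y_\infty)$,
\begin{equation}\label{layer}
\pa_sf_1^I=\CG_\CF f_1^I+2\CB\big(f^I,f_1(0)+s\,\pa_th(0)\big)-\CT\big(\CF,v_0(0)+v^I\big)+\CT\big(h^0,v_0(0)\big).
\end{equation}
Take $c=c_0/4$ in the definition of $\theta$. Then each of $f^I,v^I,f_1^I$, multiplied by $1+s^2$, is bounded by $C\theta^2$ in the above norms.

For $t\le t_1$ with $t_1$ small, $h+f^I=\CF+(h-h^0)$ is bounded below. For $t\ge t_1$ the layer is small. This proves (A1).

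\textbf{Step 3. The kinetic residual.}
The residual of \eqref{DO1} is
\[
\mathfrak r=\pa_tF+\CT(F,V)-\frac1\ve\CC(F)+\al\dv\big(F\na_m(mm:(L_\ve-c_g\Delta)Q_F)\big).
\]
The last term is $O(\ve)$. Since $\CC(h)=\CC(h^0)=0$, we have $\CC(h+f^I)=\CC(\CF)+2\CB(h-h^0,f^I)$. In every product with a layer function we expand the outer factor at $t=0$, and use $t=\ve s$. This gives
\begin{align*}
\pa_tF&=\pa_th+\ve^{-1}\CC(\CF)+\pa_sf_1^I+O(\ve),\\
\ve^{-1}\CC(F)&=\ve^{-1}\CC(\CF)+\CG_hf_1+\CG_\CF f_1^I+2\CB\big(f^I,f_1(0)+s\,\pa_th(0)\big)+O(\ve),\\
\CT(F,V)&=\CT(h,v_0)+\CT\big(\CF,v_0(0)+v^I\big)-\CT\big(h^0,v_0(0)\big)+O(\ve).
\end{align*}
By \eqref{outer} and \eqref{layer}, $\mathfrak r=O(\ve)$. It has mean zero on $\BS$. So $r=-F^{-1}\na_m\Delta_m^{-1}\mathfrak r$ satisfies \eqref{app1} and the bounds in (A3).

\textbf{Step 4. The angular velocity.}
We have $FW=-\ve^{-1}\CJ(F)+\al F\na_m(mm:L_\ve Q_F)$. The map $\CJ$ is quadratic and vanishes on $\CM$, and $D\CJ(h)f_1=h\na_m\CH f_1$. Expanding as in Step 3 and using \eqref{f1}, we get
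\begin{equation}\label{FW}
FW=-\frac1\ve\CJ(\CF)+hW_0+O(\ve+\theta^2),\qquad\CJ(\CF)=O(\theta^2).
\end{equation}
This proves (A2).

Take $B=\dot n\otimes n-n\otimes\dot n$, so that $Bn=\dot n$. By \eqref{rot} and \eqref{W0}, the field $h(b[v_0]+W_0-Bm)$ is divergence-free on $\BS$. It therefore equals $\CR\zeta$ for a bounded $\zeta$, smooth in $m$. By \eqref{FW}, $|F(Z-Bm)-\CR\zeta|\le C(\ve+\theta^2/\ve)$. This proves (A4).

\textbf{Step 5. The momentum residual.}
Let $\tau=\int m\otimes\CJ(\CF)\,dm$. For antisymmetric $B$,
\[
\int Bm\cdot\CJ(\CF)\,dm=-\al[B,Q_\CF]:Q_\CF=0,
\]
so $\tau$ is symmetric. Testing \eqref{hom} with $mm$ gives $\pa_sQ[f^I]=-2\tau$. Hence $\pa_sv^I=\beta\,\mathbb P\na\cdot\tau$. By \eqref{FW} and \eqref{sigma0},
\begin{equation}\label{sigF}
\sigma[F,V]=\ve^{-1}\tau+\sigma^L+p_0I+O(\ve+\theta^2).
\end{equation}
So the terms of size $1/\ve$ in \eqref{app2} cancel up to a gradient.

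Modulo gradients, the body force $\frac\al\ve Q_F:\na(g_\ve*Q_F)$ equals $\al Q_F:\na L_\ve Q_F$. This differs from $\al c_gQ_h:\na\Delta Q_h$ by at most $C(\ve+\theta^2)$ in $L^2$. Since $\pa_iQ_h:\pa_jQ_h=2S_2^2\,\pa_in\cdot\pa_jn$, the last expression is $\na\cdot\sigma^E$ plus a gradient. The terms $\Delta v^I$ and $V\cdot\na V-v_0\cdot\na v_0$ are $O(\theta^2)$. By \eqref{EL2} we may choose $P$ so that $\|R\|\le C(\ve+\theta^2)$. This completes (A3).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Use the pair from Proposition \ref{prop:app}. By Pinsker's inequality, $\|q(0)\|^2\le2\ve\delta_\ve$. Hence
\[
E(0)\le C\delta_\ve,\qquad\|G(0)\|_{L^\infty}^2\le C\ve^{-3/2}\|q(0)\|^2\le C\ve^{-1/2}\delta_\ve .
\]
So Proposition \ref{prop:stab} applies if $\delta_0$ is small. It gives \eqref{mainest}, because $v_R=u$ and $f_R=\phi+\ve(f_1+f_1^I)$. Next,
\[
\|\sigma[f^\ve,v^\ve]-\sigma[F,V]\|^2\le C\big(\mathfrak F+\Lambda^2\|\phi\|_{2,1}^2\big).
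\]
For $t\ge t_0$ we have $\theta\le C(t_0)\ve$. Thus \eqref{stressest} follows from \eqref{sigF}.

Suppose that \eqref{sharp} fails along a sequence. Write \eqref{DO1} as
\begin{multline*}
\pa_tf^\ve+v^\ve\cdot\na f^\ve+\dv\big(f^\ve b[v^\ve]+\al f^\ve\na_m(mm:L_\ve Q[f^\ve])\big)\\
=\ve^{-1}\big(\CG_h(f^\ve-h)+\CB(f^\ve-h,f^\ve-h)\big).
\end{multline*}
On $(t_0,T)$ the right side tends to zero in distributions. Also $\|L_\ve Q[f^\ve-h]\|\le\ve^{-1}\|f^\ve-h\|_{2,1}$ tends to zero in $L^2(t_0,T)$, and $v^\ve\to v_0$ in $L^2(t_0,T;H^1)$. We get $\pa_th+\CT(h,v_0)=0$.

By \eqref{outer}, $\CH f_1$ is then independent of $m$. By \eqref{f1}, so is
\[
\big(\tfrac12D+\al c_g\Delta Q_h\big):mm-\CA^{-1}\pa_Nh .
\]
Average over the rotations about $n$. The last term disappears, and we obtain $n\cdot(\frac12D+\al c_g\Delta Q_h)n=0$. Since $n\cdot(\Delta Q_h)n=-2S_2|\na n|^2$, this says $S_2\,n\cdot Dn=2k|\na n|^2$, a contradiction.\qed

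\section{Small Deborah number limit for data of bounded energy}

\subsection{Proof of Theorem \ref{thm:global}(a)}
In this subsection $q^\ve=Q[f^\ve]-Q_\infty$, and we pass to subsequences without comment.

\textbf{Step 1. Compactness.}
We have
\begin{equation}\label{split}
A_\ve[f^\ve|h_\infty]=\int\big(A[f^\ve]-A[h_\infty]\big)dx+\frac\al2\la q^\ve,q^\ve-g_\ve*q^\ve\ra .
\end{equation}
Both terms are nonnegative by \eqref{M}. So \eqref{EI} bounds $v^\ve$ and $\CD(q^\ve)$ in $L^\infty_tL^2_x$ and $L^\infty_t$ respectively, and bounds $\na v^\ve$ and $\sqrt{f^\ve}w^\ve$ in $L^2$.

By \eqref{qeq} with $(F,V)=(h_\infty,0)$, $\pa_tq^\ve+v^\ve\cdot\na q^\ve$ is bounded in $L^2_{t,x}$. Hence $q^\ve$ is bounded in $L^\infty(0,T;L^2)$, and $\pa_tq^\ve$ is bounded in $L^2(0,T;H^{-1})$. Mollifying $q^\ve$ at scale $\delta$ changes it by at most $C(\delta+\sqrt\ve)$ in $L^2$. By the Arzel\`a-Ascoli theorem, $Q[f^\ve]$ and $g_\ve*Q[f^\ve]$ converge in $C([0,T];L^2_{loc})$ to a map $Q_0$ with $Q_0-Q_\infty\in L^\infty(0,T;H^1)$.

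In \eqref{dec} with $F=h_\infty$, the three terms are nonnegative, so each is at most $C\ve$. By Lemma \ref{lem:Gamma}, the third term forces $Q_0=Q[h_n]$ for a unit field $n$. Then $\tilde f\to h:=h_n$, and the first term gives the asserted convergence of $f^\ve$.

By \eqref{c1} and \eqref{dq}, $\pa_tv^\ve$ is bounded in $L^2(0,T;H^{-3})$. The convergence of $v^\ve$ follows from the Aubin-Lions lemma.

\textbf{Step 2. The Leslie stress.}
Let $\sqrt{f^\ve}w^\ve\rightharpoonup\sqrt h\,W_0$ in $L^2$. Since $\sqrt{f^\ve}\to\sqrt h$ in $L^2_{loc}$, we may pass to the limit in \eqref{DO1}. This gives $\dot Q_0\in L^2_{t,x}$ and, by the chain rule, \eqref{W0} for almost every $(x,t)$.

Relation \eqref{fz} holds with $F=h$, $z=w^\ve$ and $a=mm:(g_\ve*Q[f^\ve]-Q_0)$. For a fixed $\zeta\in C^1(\BS)$, Lemma \ref{lem:key} gives
\[
\Big|\int_\BS\frac{f^\ve}h\,\CR\zeta\cdot w^\ve dm\Big|\le C\,|g_\ve*Q[f^\ve]-Q_0|\,\|\sqrt{f^\ve}w^\ve\|_{L^2_m}\to0\quad\text{in }L^1_{loc}.
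\]
Hence $\int\CR\zeta\cdot W_0\,dm=0$ for all $\zeta$, so $W_0$ is a gradient on $\BS$. Lemma \ref{lem:Leslie} now applies, and $\sigma[f^\ve,v^\ve]\rightharpoonup\sigma^L+p_0I$.

\textbf{Step 3. The director equation.}
By \eqref{dq}, $d_\ve q^\ve\rightharpoonup y\cdot\na Q_0$ in $L^2(\rho(y)\,dxdydt)$ for each rapidly decreasing weight $\rho$. For antisymmetric $B\in C_c^\infty$, the definition of $w^\ve$ gives
\[
\iint f^\ve w^\ve\cdot Bm=\frac\al\ve\int[B,Q[f^\ve]]:g_\ve*Q[f^\ve]\,dx .
\]
Integrate in time. By \eqref{torque}, the left side tends to $\int\!\!\int(\ga_1N+\ga_2Dn)\cdot Bn$. By \eqref{c2}, the right side tends to
\[
-\al c_g\int\!\!\int[\pa_iB,Q_0]:\pa_iQ_0=-k\int\!\!\int(\pa_iB)n\cdot\pa_in .
\]
This is \eqref{weakEL}.

\textbf{Step 4. The Ericksen stress and the energy.}
For a divergence-free test field $Y$, \eqref{c1} gives
\[
\CK_{f^\ve}(Y)=-\frac\al4\int\!\!\int|d_\ve q^\ve|^2\,y_i\,\pa_iY_j\,\pa_jg(y)\,dxdy+O(\sqrt\ve).
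\]
Write $d_\ve q^\ve=y\cdot\na Q_0+e^\ve$ and expand the square. The cross term tends to zero. After integration by parts in $y$, the main term equals $\al c_g\int(\pa_iQ_0:\pa_jQ_0)\,\pa_iY_j=-\int\sigma^E_{ij}\pa_iY_j$. Define $\mathfrak d$ as the weak-$*$ limit of $-\frac\al4\int|e^\ve|^2\,y\otimes\na g\,dy$. It is symmetric because $g$ is radial, and we obtain the momentum equation.

Put $\varrho^\ve=Q[f^\ve]-Q_0$. By \eqref{dq}, $|\mathfrak d(t)|(\BR)$ is at most a constant times the weak-$*$ limit in $L^\infty_t$ of $\CD(\varrho^\ve)$. On the other hand, $\varrho^\ve(t)\rightharpoonup0$ in $L^2$ and $\CD(\varrho^\ve)$ is bounded. By Plancherel's theorem,
\[
\frac\al{2\ve}\la q^\ve,q^\ve-g_\ve*q^\ve\ra=\frac k2\|\na n\|^2+\frac\al{2\ve}\la\varrho^\ve,\varrho^\ve-g_\ve*\varrho^\ve\ra+o(1).
\]
Integrate \eqref{EI} against a nonnegative function of $t$. Then \eqref{split}, weak lower semicontinuity and \eqref{diss0} give \eqref{limEI}.\qed

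\subsection{Proof of Theorem \ref{thm:global}(b)}
Apply Proposition \ref{prop:app} with $f_\ini=h_{n(0)}$ and $f'=f_1^\perp(0)$. All layer functions vanish, so $(F,V)=(h+\ve f_1^\perp,v_0)$ is admissible with $\theta=0$. It remains to estimate $E(0)$.

At $t=0$ we have
\[
A_\ve[h_{n^\ve}|F]=\int\Big(H(h_{n^\ve}|F)-\frac\al2|q|^2\Big)dx+\frac\al2\la q,q-G\ra .
\]
The last term is at most $C\ve\|\na q\|^2$, and $\|q\|_{H^1}\le C(\|n^\ve-n\|_{H^1}+\ve)$. The first integrand equals
\[
A[h_{n^\ve}]-A[F]-\int_\BS(\ln F-\al\,mm:Q_F)(h_{n^\ve}-F)\,dm .
\]
Since $A[h_{n^\ve}]=A[h]$ and $h$ is a critical point, this is
\[
-\ve\int_\BS\CH f_1^\perp\,(h_{n^\ve}-h)\,dm+O\big(\ve^2\|f_1^\perp\|_{L^\infty_m}^2\big).
\]
Now $\CH f_1^\perp$ is orthogonal to $T_h\CM$, and $h_{n^\ve}-h$ lies within $C|n^\ve-n|^2$ of that space. So the first term is at most $C\ve|n^\ve-n|^2$. Hence
\[
E(0)\le C\big(\ve+\|n^\ve-n(0)\|_{H^1}^2+\|v^\ve(0)-v_0(0)\|^2\big),
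\]
and Proposition \ref{prop:stab} gives the estimate. If the bound tends to zero, then $\CD(\varrho^\ve)\to0$ on $[0,T]$, so $\mathfrak d=0$ there.\qed

\section{Global existence of weak solutions}

We prove Theorem \ref{thm:ex}. The strategy is the propagation of compactness introduced for the Doi model by Lions and Masmoudi \cite{LM}. Here $\ve$ is fixed and constants may depend on it and on $T$. We write $q=Q_f-Q_\infty$ and $G=g_\ve*q$. Modulo a gradient, the body force in \eqref{DO2} is $\frac{\al\beta}\ve\,q:\na G$.

\subsection{Approximate solutions}
Let $J=J_j$ be a nonnegative even mollifier in $x$ with support of radius $1/j$, and put $\tilde v=Jv$. We solve
\begin{align*}
&\pa_tf+\tilde v\cdot\na f=\CL f:=\frac1\ve\Delta_mf-\dv\Big(f\,b[\tilde v]+\frac\al\ve f\na_m(mm:g_\ve*Q_f)\Big),\\
&\pa_tv+\tilde v\cdot\na v+\na p=\nu\Delta v+\beta J\Big(\na\cdot\sigma[f,\tilde v]+\frac\al\ve\,q:\na G\Big),\qquad\na\cdot v=0 .
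\end{align*}
The initial velocity is $Jv(0)$. For the initial density, we replace $f(0)$ by $h_\infty$ for $|x|>j$, mollify in $x$, and apply for time $1/j$ the semigroup generated by $\dv(h_\infty\na_m(\cdot/h_\infty))$. These operations do not increase $\int H(\cdot|h_\infty)dx$. They produce smooth positive data converging to $f(0)$ in $\|\cdot\|_{2,1}$.

Picard iteration gives a local smooth solution $(f_j,v_j)$. It persists while $\|v_j\|+\|q_j\|$ is bounded, since this quantity controls all derivatives of the coefficients of the kinetic equation. It satisfies \eqref{EI} with equality, with $D_{\tilde v_j}$ in place of $D_{v_j}$.

Let $(\phi,\phi')_*=\int_\BS\phi\,(1-\Delta_m)^{-3}\phi'\,dm$, with norm $|\cdot|_*$. Probability densities are bounded in $H^{-2}(\BS)$, and $|\cdot|_*$ controls every polynomial moment. For a smooth tangent field $X$, the symmetric part of the operator $(1-\Delta_m)^3X\cdot\na_m$ has order six. Applying this to $(1-\Delta_m)^{-3}\phi$, and freezing the coefficients of $\CL_j$, we get
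\begin{equation}\label{Lj}
(\CL_j\phi,\phi)_*\le C(1+|\na\tilde v_j|)\,|\phi|_*^2\qquad(\phi\in H^{-2}(\BS)).
\end{equation}

\textbf{Step 1. Uniform bounds and tightness.}
The function $e_j=|f_j-h_\infty|_*^2$ is bounded. Since $|\CL_jh_\infty|_*\le C(|\na\tilde v_j|+|G_j|)$, \eqref{Lj} gives
\[
(\pa_t+\tilde v_j\cdot\na)e_j\le C\big(e_j+|\na\tilde v_j|^2+|G_j|^2\big).
\]
Write $\sigma[f_j,\tilde v_j]=\mathbb M_j\na\tilde v_j+\sigma^e_j$. The viscous tensor $\mathbb M_j$ is bounded and nonnegative. After integration by parts in $m$, the elastic part is a sum of moments of $f_j$, and $|\sigma^e_j|\le C(e_j^{1/2}+|G_j|)$.

Test the momentum equation with $\chi v_j$, and add a small multiple $c'$ of the inequality for $e_j$, tested with $\chi$. We obtain
\begin{equation}\label{loc}
\frac d{dt}\int\chi\big(|v_j|^2+c'e_j\big)+\frac\nu2\int\chi|\na v_j|^2\le C\int\chi\big(|v_j|^2+c'e_j\big)+\|\na\chi\|_{L^\infty}\,\omega_j(t).
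\end{equation}
The last term collects the fluxes and the commutators of $\chi$ with $J$ and with convolution by $|g_\ve|$ and $|\na g_\ve|$.

For $\chi=1$, \eqref{loc} bounds $v_j$ in $L^\infty_tL^2\cap L^2_tH^1$ and $e_j$ in $L^\infty_tL^1$. So the solutions are global. The energy identity then bounds the entropy and the dissipation. The pressure is bounded in $L^{4/3}_tL^2$, because $\tilde v_j\otimes v_j$ and the stress are bounded in that space and $q_j:\na G_j$ is bounded in $L^\infty_tL^{6/5}$. Hence $\omega_j$ is bounded in $L^1(0,T)$.

Now take $0\le\chi\le1$ with $\chi=0$ for $|x|\le\varrho$, $\chi=1$ for $|x|\ge2\varrho$, and $|\na\chi|\le C/\varrho$. Then \eqref{loc} shows that $|v_j|^2+e_j$ is tight, uniformly in $j$ and $t\le T$. Along a subsequence,
\begin{gather*}
v_j\to v\ \text{ in }C_w([0,T];L^2)\cap L^3_{t,x},\qquad f_j(t)\rightharpoonup f(t)\ \text{ in }L^1_{loc}\text{ for every }t,\\
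q_j\to q\ \text{ in }C_tH^{-1},\qquad G_j\to G\ \text{ in }C_tH^l\text{ for every }l .
\end{gather*}

\subsection{Strong convergence}
A bar denotes a weak limit. Put $\Theta=\overline{|f_j-f|_*^2}$, which lies in $L^\infty_t(L^1\cap L^\infty)$. We show that $\Theta=0$.

\textbf{Step 2. Oscillations of the velocity gradient.}
We claim that
\begin{equation}\label{osc}
\overline{|\na\tilde v_j-\na v|\,|f_j-f|_*}\le C(1+|\na v|)\,\Theta .
\end{equation}
Let $\sigma_j=\sigma[f_j,\tilde v_j]\rightharpoonup\bar\sigma$ in $L^2$. Pass to a subsequence along which $\int_{|\sigma_j-\bar\sigma|\le\lambda}|\sigma_j-\bar\sigma|^2$ converges for each integer $\lambda$. Let $\lambda_j\to\infty$ slowly, and put $s_j=(\sigma_j-\bar\sigma)1_{|\sigma_j-\bar\sigma|\le\lambda_j}$. Then $|s_j|^2$ is equi-integrable, $\sigma_j-\bar\sigma-s_j\to0$ in $L^{3/2}$, and $s_j\rightharpoonup0$ in $L^2$.

Let $Y_j$ solve the Stokes system $\pa_tY_j-\nu\Delta Y_j+\na\pi_j=\beta J\na\cdot s_j$, $\na\cdot Y_j=0$, with zero data. We use the standard estimate that, for the Stokes system with forcing $\na\cdot s$, the map from $s$ to the velocity gradient is bounded on $L^p_{t,x}$ for $1<p<\infty$. It has two consequences.
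\begin{itemize}
\item The difference $v_j-v-Y_j$ solves a Stokes system whose data tend to zero in $L^2$. Its forcing is the divergence of a term tending to zero in $L^{3/2}+L^2$, plus a term tending to zero in $L^2_tH^{-1}$. So $\na\tilde v_j-\na v-\na JY_j\to0$ in $L^1_{loc}$.
\item The sequence $s_j$ is the sum of a part bounded in $L^4$ and an arbitrarily small part in $L^2$. So $|\na Y_j|^2$ and $|\na JY_j|^2$ are equi-integrable.
\end{itemize}
Moreover $Y_j\to0$ in $L^2_{loc}$ and $\pi_j$ is bounded in $L^2$. The local energy identity for $Y_j$ and Jensen's inequality give
\[
\nu\,\overline{|\na JY_j|^2}\le\nu\,\overline{|\na Y_j|^2}=-\beta\,\overline{s_j:\na JY_j}.
\]
Up to terms tending to zero locally in measure,
\[
s_j=\mathbb M_j\na JY_j+(\mathbb M_j-\mathbb M)\na v+(\sigma_j^e-\sigma^e)+(\sigma[f,v]-\bar\sigma),
\]
where $\mathbb M$ and $\sigma^e$ are computed from $f$. Since $\mathbb M_j\ge0$, we have, with the same proviso,
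\[
-s_j:\na JY_j\le C(1+|\na v|)\,|f_j-f|_*\,|\na JY_j|+(\bar\sigma-\sigma[f,v]):\na JY_j .
\]
Both sides are locally equi-integrable, so the inequality passes to the weak limits. The last term has limit zero. The Cauchy-Schwarz inequality gives $\overline{|\na JY_j|^2}\le C(1+|\na v|)^2\Theta$, and \eqref{osc} follows.

\textbf{Step 3. Propagation of compactness.}
Passing to the limit in the equations for $f_j$ and $|f_j|_*^2$ gives
\[
(\pa_t+v\cdot\na)f=\overline{\CL_jf_j},\qquad(\pa_t+v\cdot\na)\overline{|f_j|_*^2}=2\,\overline{(\CL_jf_j,f_j)_*}.
\]
Apply the DiPerna-Lions chain rule \cite{DL} to each spherical harmonic coefficient of $f$, and sum. The sum converges because $f$ is bounded in $H^{-2}(\BS)$ and $\overline{\CL_jf_j}\in L^2_{loc}(H^{-4}(\BS))$. We obtain
\[
(\pa_t+v\cdot\na)\Theta=2\,\overline{(\CL_jf_j,f_j-f)_*},\qquad\Theta(0)=0 .
\]
Write $\CL_jf_j=\CL_j(f_j-f)+(\CL_j-\CL)f+\CL f$, where $\CL$ has the limit coefficients. The last term contributes zero. Also $|(\CL_j-\CL)f|_*\le C(|\na\tilde v_j-\na v|+|G_j-G|)$. By \eqref{Lj}, \eqref{osc} and the boundedness of $|f_j-f|_*$,
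\[
(\pa_t+v\cdot\na)\Theta\le C(1+|\na v|)\,\Theta .
\]
For $\delta>0$ put $\Theta_\delta=\ln(1+\Theta/\delta)$. Since $\Theta/(\Theta+\delta)\le\min(1,\Theta_\delta)$, renormalization gives
\[
\frac d{dt}\int\Theta_\delta\,dx\le C\int\Theta_\delta\,dx+C\|\na v\|^2 .
\]
So $\int\Theta_\delta\,dx$ is bounded uniformly in $\delta$. This forces $\Theta=0$.

\textbf{Step 4. Conclusion.}
All moments of $f_j$ now converge boundedly and, along a subsequence, almost everywhere. We can therefore pass to the limit in the products with $\na\tilde v_j$, and $(f,v)$ solves \eqref{DO1}--\eqref{DO2}. For each $t$ we have $\la q_j,G_j\ra\to\la q,G\ra$. The kinetic energy, the entropy and the viscous dissipation are weakly lower semicontinuous. So is $\iint|f_jw_j|^2/f_j$, which is convex in $(f_j,f_jw_j)$. This gives \eqref{EI}. A diagonal argument in $T$ completes the proof of Theorem \ref{thm:ex}.\qed

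\end{document}
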